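\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\begin{document}

\title[Sup-norms of newforms of prime power level]{Sup-norms of Maass newforms of prime power level:\\ the Weyl exponent for twists}
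\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a fixed odd prime. Consider an $L^2$-normalized Hecke--Maass newform $f$ of level $N=p^n$ and bounded eigenvalue, whose character has conductor at most $p^{\lceil n/2\rceil}$. Let $C$ be the level of the twist of $f$ that has tame character. We prove that $\|f\|_\infty\ll N^{1/6+\eps}+N^{1/8+\eps}C^{1/12}$. This is a bound of Weyl strength whenever $C\ll N^{1/2}$. For every $f$ with trivial character we also prove that $\|f\|_\infty\ll N^{9/44+\eps}$.

These results improve Saha's exponent $1/4$. The second also improves the exponent $5/24$ of Assing and Toma. We use no amplifier. Instead we split off the trace variable from a theta kernel and estimate the $L^2$-norm of the remaining ternary theta series.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Throughout, $f$ denotes a cuspidal Hecke--Maass newform of weight zero with level $N$, nebentypus $\chi$ and eigenvalue $\lambda$. It is scaled so that $|f|^2$ has mean value $1$ on $\Gamma_0(N)\backslash\mathbb H$. Write $N=N_0N_1$, where $N_0^2$ is the largest square dividing $N$. Let $M$ be the conductor of $\chi$ and let $M_1=M/\gcd(M,N_1)$. Saha \cite{Sa} proved that
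\[
\|f\|_\infty\ll_\eps N_0^{1/6+\eps}N_1^{1/3+\eps}M_1^{1/2}\lambda^{5/24+\eps}.
\]
We are concerned with the depth aspect, in which $N=p^n$ for a fixed odd prime $p$, and with the case $M_1=1$. Here Saha's exponent of $N$ is $1/4$. Assing and Toma \cite{AT} obtained $(N\lambda)^{5/24+\eps}$ when $\chi$ is trivial, $4\mid n$ and $\lambda$ is large.

Our first bound involves one more invariant. There is a unique Dirichlet character $\eta$, of $p$-power order and conductor, such that the conductor of $\chi\eta^2$ divides $p$. Let $C$ be the level of the newform attached to $f\otimes\eta$. If $M_1=1$, then $C$ divides $N_1^2$, so that $C\le pN$.

\begin{theorem*}[Theorem \ref{t:main}]
Let $p$ be an odd prime, let $N=p^n$, and suppose that $M_1=1$.
\begin{enumerate}
\item We have $\|f\|_\infty\ll N^{1/6+\eps}+N^{1/8+\eps}C^{1/12}$.
\item If $\chi$ is trivial, then $\|f\|_\infty\ll N^{9/44+\eps}$.
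\end{enumerate}
The implied constants depend only on $p$, $\eps$ and an upper bound for $\lambda$.
\end{theorem*}

For example, let $f$ be the twist of a newform of level $p^r$ and trivial character by a primitive character modulo $p^j$. If $j\ge r$, then (1) gives $\|f\|_\infty\ll N^{1/6+\eps}$, uniformly in the form being twisted. For even $f$, Hecke's integral gives $L(1/2,f)\ll N^\eps\|f\|_\infty$. So (1) contains, for these forms, a Weyl bound of the kind proved by Blomer and Mili\'cevi\'c \cite{BM}, and a smaller exponent would give a sub-Weyl bound.

The table lists the exponents of $N$.
\[
\begin{array}{lccc}
\toprule
\text{family, with }M_1=1&\text{\cite{Sa}}&\text{\cite{AT}}&\text{this paper}\\
\midrule
\text{all forms}&1/4&&5/24\\
\chi\text{ trivial}&1/4&5/24&9/44\\
C\ll N^{3/4}&1/4&&3/16\\
C\ll N^{1/2}&1/4&&1/6\\
\bottomrule
\end{array}
\]

One would like the exponent $1/6$ for all forms with $M_1=1$. We do not reach it when $C$ is much larger than $N^{1/2}$. Nor do we improve on \cite{Sa} in the eigenvalue aspect or when $M_1>1$.

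\subsection{Organization of this paper}
The rest of the introduction describes the method and its sources. In Section \ref{s:local} we construct two families of $p$-adic test functions, one for each part of the theorem. In Section \ref{s:global} we prove a global inequality and apply it to both.

\subsection{Amplification and theta kernels}
The exponent $5/24$ goes back to the amplification method of Iwaniec and Sarnak \cite{IS} in the eigenvalue aspect. On compact arithmetic surfaces, Marshall \cite{Ma} proved the local bound $N^{1/4+\eps}$ in the depth aspect, and Hu and Saha \cite{HS} lowered the exponent to $5/24$ by amplification. Highly ramified characters were studied by Comtat \cite{Co}. For squarefree level, Khayutin, Nelson and Steiner \cite{KNS} obtained the exponent $1/4$ by using a theta kernel in place of an amplifier.

We also start from the theta kernel of the quadratic space $(M_2,\det)$. Pairing it with a vector of the representation $\pi$ of $f$ gives quadratic expressions in the values of automorphic forms in $\pi$. On the diagonal, the kernel is essentially the product of a unary theta series $\vartheta$, in the trace variable, and a ternary theta series $\Theta$. This factorization is central to Nelson's work on quantum variance \cite{Ne}. We move $\vartheta$ next to the cusp form and apply the Cauchy--Schwarz inequality. This is a counterpart, for periods, of the way Blomer, Khan and Young \cite{BKY} separate the two factors of a triple product $L$-function. By a form of the Rallis inner product formula \cite{Ra}, which we prove directly, $\|\Theta\|^2$ is a sum over integer matrices.

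\subsection{The two test functions}
For part (1), the quadratic expression is essentially the $L^2$-mass of $f$ in a $p$-adic ball of radius $1/U$. (For archimedean balls, such masses were studied under the Lindel\"of hypothesis by Young \cite{Yo}.) The vector that we pair with the kernel is an eigenvector for a lower unipotent group. This group is larger when $C$ is smaller, and it lets us discard most of $\Theta$. The result is $\|f\|_\infty^2\ll N^\eps(N_1/U+(N_1U)^{1/2})$ with $U^3\asymp\max(N_1,C)$.

For part (2), we cut the newvector into about $L$ localized pieces and bound a signed sum of their squares. The pieces are relatives of the minimal vectors of \cite{HNS} and the microlocalized vectors of \cite{AT}. Estimating the resulting matrix sum by absolute values leads to $5/24$ again. We gain by summing over the trace of the matrix first.

\subsection{Notations}
Implied constants may depend on $p$, $\eps$ and an upper bound for $\lambda$. We may therefore assume that $n$ is large. The letters $A,D,L,R,U,X,\Delta$ denote powers of $p$. We put
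\[
n(x)=\mat1x01,\qquad \bar n(x)=\mat10x1,\qquad a(y)=\mat y001,\qquad H=\mat100{-1}.
\]
Let $V$ be the space of trace zero matrices $\xi=\mat{\xi_0}{\xi_+}{\xi_-}{-\xi_0}$. We write a general matrix as $t+x$ with $t$ scalar and $x\in V$, so that $\det(t+x)=t^2+\det x$. Accordingly, $(\Phi_1\otimes\Phi)(t+x)=\Phi_1(t)\Phi(x)$.

\section{Local calculations}\label{s:local}

\subsection{Preliminaries}
In this section $|\cdot|$ denotes the $p$-adic absolute value on $\Q_p$. Let $K=\GL_2(\Z_p)$, let $K(R)=1+RM_2(\Z_p)$, and let $Z$ be the centre of $\GL_2(\Q_p)$. Let $\psi$ be the standard additive character, of conductor $\Z_p$. On $V$ and on $M_2$ we give the integral points volume $1$ and put $\hat\Phi(\xi)=\int\Phi(x)\psi(\tr x\xi)\,dx$.

Let $\pi$ be the local component at $p$ of the representation attached to $f\otimes\eta$. It has conductor $C$, and its central character is trivial on $1+p\Z_p$. We use the Kirillov model, in which $(\pi(n(x)a(u))v)(y)=\psi(xy)v(uy)$ and $\|v\|^2=\int|v|^2d^\times y$, with $\vol(\Z_p^\times)=1$. For a function $F$ supported on $K$ we write $\pi(F)=\int F(\gamma)\pi(\gamma)\,d\gamma$.

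Since $M\mid N_1$, the local $L$-factor of $f$ is $1$, and its newvector is $\one_{\Z_p^\times}$. Twisting by $\eta$ and translating by $a(N_1)$, we obtain the unit vector
\[
v_0(y)=\eta(y)\one_{N_1^{-1}\Z_p^\times}(y)
\]
of $\pi$. Here $\eta$ also denotes the local character, whose conductor divides $N_1$. The vector $v_0$ is fixed by $n(N_1\Z_p)$ and $\bar n(N_0\Z_p)$. It is not fixed by $\bar n(p^{-1}N_0\Z_p)$, because $f$ is new.

\subsection{Our goal}
For a Schwartz function $\Phi$ on $V$ and $\gamma\in\GL_2(\Q_p)$, put
\[
\Psi_\Phi(\gamma)=\int_V\Phi(\gamma x\gamma^{-1})\overline{\Phi(x)}\,dx .
\]
Then $|\Psi_\Phi|\le\|\Phi\|^2$ and $\Psi_\Phi=\Psi_{\hat\Phi}$. We call $\Phi$ \emph{admissible} if
\begin{itemize}
\item the average of the conjugates of $\Phi$ over some compact subgroup is zero, and
\item $\Psi_\Phi$ vanishes outside $ZK(p)$.
\end{itemize}
In that case we restrict $\Psi_\Phi$ to $K$ and extend it by zero to $M_2(\Q_p)$.

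Our global inequality applies to admissible $\Phi$, and its strength depends on $\Psi_\Phi$ and $\hat\Psi_\Phi$. Propositions \ref{p:first} and \ref{p:second} provide the functions we need.

\subsection{A decomposition of the newform}

\begin{lemma}\label{l:arcs}
Suppose that $p\mid U$ and $U^2\mid N_0$, and put $R=N_1/U$. For $\theta\in\Z_p^\times$, let $v_\theta$ be the restriction of $v_0$ to $N_1^{-1}(\theta+U\Z_p)$. There are $\mu,\kappa\in\Z_p$ with $|\kappa|=N_0/N_1$ such that
\[
\pi(1+Y)v_\theta=\psi\big(\tr(\xi_\theta Y)/N_1\big)v_\theta,\qquad \xi_\theta=\mat{\mu}{\kappa/\theta}{\theta}{-\mu},
\]
for all $Y\in\mat{R\Z_p}{R\Z_p}{(N_0/U)\Z_p}{R\Z_p}$. If $\chi$ is trivial we may take $\mu=0$.
\end{lemma}

\begin{proof}
The matrices $1+Y$ form a group. Those with $Y\in\mat{N_1\Z_p}{N_1\Z_p}{N_0\Z_p}{N_1\Z_p}$ fix $v_0$, and modulo these the group law is addition of $Y$. So $v_0$ is an orthogonal sum of eigenvectors with characters $\psi(\tr(\xi Y)/N_1)$, where $\xi\in V$ is integral.

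Conjugation by $a(1+U\Z_p)$ fixes these characters. Hence each component transforms under $a(1+U\Z_p)$ as $v_0$ does. The action of $n(R\Z_p)$ shows that the component is supported on $N_1^{-1}(\xi_-+U\Z_p)$, and that the components with a given $\xi_-$ add up to the restriction of $v_0$ to that set. It follows that the components are exactly the $v_\theta$.

The group $a(\Z_p^\times)$ permutes the lines they span transitively, which gives the shape of $\xi_\theta$. The value of $|\kappa|$ follows because $v_0$ is fixed by $\bar n(N_0\Z_p)$ but not by $\bar n(p^{-1}N_0\Z_p)$. If $\chi$ is trivial, then the diagonal matrices of $K$ fix $v_0$, so we may take $\mu=0$.
\end{proof}

\begin{lemma}\label{l:majorant}
Let $R$ be as in Lemma \ref{l:arcs} and let $k\in K$. Then $|\pi(k)v_0|\le w$ for a function $w$ that is invariant under $1+R\Z_p$ and satisfies $\|w\|^2\ll\log N$.
\end{lemma}

\begin{proof}
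Take $w=\sum_{\theta\bmod U}|\pi(k)v_\theta|$. Each $\pi(k)v_\theta$ is an eigenvector for $K(R)$, which gives the invariance. It is supported on $N_1^{-1}(n_\theta+U\Z_p)$, where $n_\theta$ is the lower left entry of $k\xi_\theta k^{-1}$. Since $\|v_\theta\|^2\ll1/U$, it suffices to show that $n_\theta\equiv n_{\theta'}\pmod U$ for $O(U\log N)$ pairs.

If $(c,d)$ is the bottom row of $k$, the congruence reads
\[
(\theta-\theta')(d^2\theta\theta'+c^2\kappa)\equiv0\pmod U .
\]
If $p\mid d$, the second factor has valuation at most $1$, and there are $O(U)$ pairs. Otherwise, suppose that the two factors are divisible by $p^i$ and $p^j$ with $p^{i+j}=U$. Then $\theta^2$ is determined modulo $p^{\min(i,j)}$, and $\theta$ determines $\theta'$ modulo $p^{\max(i,j)}$. This gives $O(U)$ pairs for each $i$.
\end{proof}

\subsection{The first test function}\label{s:first}
Let $U$ now be the largest power of $p$ with $(pU)^3\le\max(N_1,C)$. Then $(pU)^3\mid N_1^2$, so $(N_1/U)^3$ is divisible by $p^3N_1$. The $p$-adic logarithm therefore gives an $m$ with $|m|\le N_1$ and
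\[
\eta\Big(\frac{1+z}{1-z}\Big)=\psi(2mz)\qquad(z\in(N_1/U)\Z_p).
\]
For $p^3\mid A\mid U$, let $\sigma_A$ be the indicator function of
\[
\{\xi\in V:\ |\xi_0-m|\le N_1/A,\ \ |\xi_-|=N_1,\ \ |\xi_+|=N_0\}.
\]
Define $\Phi_A$ by $\hat\Phi_A=\sigma_A$, and put $P_A=\pi(U\one_{1+U\Z_p}\otimes\Phi_A)$.

\begin{lemma}\label{l:proj}
The operator $P_A$ is an orthogonal projection. It fixes $v_0$, and its image is fixed by $K(N_1)$. On the support of $\one_{1+U\Z_p}\otimes\Phi_A$ the determinant lies in $1+U\Z_p$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset V$ be the lattice defined by $x_0\in(N_1/A)\Z_p$, $x_+\in(N_1/p)\Z_p$, $x_-\in(N_0/p)\Z_p$. Since $U\mid(N_1/U)^2$, we have $\det\Lambda\subset U\Z_p$. Also $[\Lambda,\Lambda]\subset N_1M_2(\Z_p)$. Now
\[
(t+x)(t'+x')=tt'+\tfrac12\tr(xx')+tx'+t'x+\tfrac12[x,x'].
\]
So $\G_A=1+U\Z_p+\Lambda$ is a group. For $\xi$ in the support of $\sigma_A$, the map $t+x\mapsto\psi(\tr x\xi)$ is a character of $\G_A$, trivial on $K(N_1)$.

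The support of $\sigma_A$ is a union of cosets of the dual lattice of $\Lambda$. Thus the test function is supported on $\G_A$, and $P_A$ is the sum of the projections attached to these characters. Finally, apply Lemma \ref{l:arcs} with $p$ in place of $U$. Each resulting $v_\theta$ transforms under $\G_A$ by the character with $(\xi_0,\xi_+,\xi_-)=(m,\kappa/(\theta N_1),\theta/N_1)$, as one checks on diagonal and unipotent elements.
\end{proof}

The next lemma is the reason that $C$ appears in the theorem.

\begin{lemma}\label{l:eigen}
Let $X=\max(U^2,C/U)$, so that $X\asymp U^2$. The vector $W=\one_{1+U\Z_p}$ of $\pi$ is an eigenvector for $\bar n(X\Z_p)$.
\end{lemma}

\begin{proof}
The newvector of $\pi$ is supported on $\Z_p$ and equals $1$ on $\Z_p^\times$. So $W$ is a linear combination of its translates by $n(x)$ with $x\in U^{-1}\Z_p$. For such $x$ and $c\in XU\Z_p$, the matrix $n(-x)\bar n(c)n(x)=\mat{1-xc}{-x^2c}{c}{1+xc}$ fixes the newvector. Hence $\bar n(XU\Z_p)$ fixes $W$.

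Let $u\in X\Z_p$ and $W'=\pi(\bar n(u))W$. For $t\in1+U\Z_p$ we get $\pi(a(t))W'=\pi(\bar n(u/t))W=W'$. For $x\in U^{-1}\Z_p$, put $t=1+xu\in1+U\Z_p$. Then
\[
n(x)\bar n(u)=\bar n(u/t)\diag(t,t^{-1})\,n(x/t),
\]
and so $\pi(n(x))W'=\psi(x)W'$. Thus $W'$ is supported on $1+U\Z_p$ and is constant there.
\end{proof}

\begin{proposition}\label{p:first}
Let $p^4\mid A\mid U$, and let $\mathcal D$ be a coset of $X^{-1}\Z_p$. The function
\[
(\sigma_A-p^{-1}\sigma_{A/p})(\xi)\,\one_{\mathcal D}(\det\xi)
\]
is a sum of $O(1)$ functions $\hat\Phi$, where each $\Phi$ is admissible and has the following properties.
\begin{enumerate}
\item $\|\Phi\|^2\ll N_1X/A$.
\item $\Psi_\Phi$ is supported on matrices that are diagonal modulo $A/p^3$.
\item $\hat\Psi_\Phi(\gamma/A)\ll A^{-2}\|\Phi\|^2$, and this vanishes unless $\gamma$ is integral, nonsingular and antidiagonal modulo $A/p^3$.
\end{enumerate}
\end{proposition}

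\begin{proof}
Put $r=pN_1/A$, so that $r\le N_0/p^2$. Detect the condition defining $\sigma_A$ by additive characters on the support of $\sigma_{A/p}$, and split $N_1\xi_-$ into classes modulo $p$. Up to bounded constants, the pieces are $\sigma(\xi)=\psi(\alpha\xi_0)\one_\XX(\xi)$, where $|\alpha|=p/r$ and
\[
\XX=\{\xi:\ |\xi_0-m|\le r,\ \ N_1\xi_-\in\theta+p\Z_p,\ \ |\xi_+|=N_0,\ \ \det\xi\in\mathcal D\}
\]
for a unit $\theta$. Integrating first in $\xi_+$ gives $\vol(\XX)\le rX$. This is (1).

\emph{Step 1: a transformation law.} Write $\langle x,\xi\rangle=\frac12\tr(x\xi)$. For $Y\in V$ put
\[
\|Y\|=\max(pr|Y_0|,\ N_1|Y_+|,\ N_0|Y_-|).
\]
We have $(1+Y)\xi(1+Y)^{-1}=\xi+\big([Y,\xi]+\frac12[Y,[Y,\xi]]\big)/\det(1+Y)$. Suppose that $\|Y\|\le r$ and $\xi\in\XX$. Then the $0,+,-$ entries of $[Y,\xi]$ have size at most $r$, $N_0/p$, $N_1/p$. The same holds for $[Y,[Y,\xi]]$, with $r/p$ in place of $r$. So conjugation by $1+Y$ preserves $\XX$, and
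\begin{equation}\label{e:law}
\sigma\big((1+Y)\xi(1+Y)^{-1}\big)=\psi\big(\alpha\langle[Y,\xi],H\rangle\big)\sigma(\xi).
\end{equation}
Here $\langle[Y,\xi],H\rangle=Y_+\xi_--Y_-\xi_+$. In particular, $\sigma$ has average zero under each of the groups $\{n(b):|b|\le r/N_1\}$ and $\{\bar n(c):|c|\le r/N_0\}$. For $\xi\in\XX$ we also have
\begin{equation}\label{e:norm}
\|Y\|=\max\big(pr|\langle Y,H\rangle|,\ |\langle Y,\xi\rangle-\langle Y,H\rangle\langle H,\xi\rangle|,\ |\langle[Y,\xi],H\rangle|\big).
\end{equation}

\emph{Step 2: the support.} Suppose that $\Psi_\sigma(\gamma)\ne0$. Put $H'=\gamma^{-1}H\gamma$ and $\|Y\|'=\|\gamma Y\gamma^{-1}\|$. In the integral defining $\Psi_\sigma(\gamma)$, conjugate $\xi$ by $1+Y$ and average over the lattice $\|Y\|,\|Y\|'\le r$. By \eqref{e:law} there is $\xi\in\XX\cap\gamma^{-1}\XX\gamma$ for which $Y\mapsto\psi(\alpha\langle[Y,\xi],H'-H\rangle)$ is trivial on this lattice. Equivalently,
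\begin{equation}\label{e:stat}
|\langle[Y,\xi],H'-H\rangle|<\max(\|Y\|,\|Y\|')\qquad\text{for all }Y\ne0.
\end{equation}
The norm $\|Y\|'$ is given by \eqref{e:norm} with $H'$ in place of $H$. Put
\[
\tau=\langle H,H'\rangle,\quad \ell=\langle H,\xi\rangle,\quad \ell'=\langle H',\xi\rangle,\quad \delta=\langle[H,H'],\xi\rangle,
\]
and let $u=\ell'-\tau\ell$ and $u'=\ell-\tau\ell'$. Then $H'_+\xi_-+H'_-\xi_+=2u$, $H'_+\xi_--H'_-\xi_+=\delta$ and $H'_+H'_-=1-\tau^2$. Using also the symmetry between $H$ and $H'$, we get
\begin{equation}\label{e:gram}
|4u^2-\delta^2|=|1-\tau^2|N=|4u'^2-\delta^2| .
\end{equation}

Let $s=\max(|u|,|\delta|)$. We claim that $s\le pr$. Suppose not. Then $s>pr\max(1,|\tau|)$, because \eqref{e:gram} gives $s\ge|\tau|N^{1/2}$ when $|\tau|>1$. Taking $Y=H'$ in \eqref{e:stat} gives $|\delta|<s$. So $|u|=|u'|=s$ by \eqref{e:gram}.

Next take $Y=[H,H']$. It is orthogonal to $H$ and $H'$, and $\langle[Y,\xi],H\rangle=4u$ and $\langle[Y,\xi],H'\rangle=-4u'$. So \eqref{e:stat} gives $|u+u'|<s$. As $p$ is odd, it follows that
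\[
s=|u-u'|=|(1+\tau)(\ell'-\ell)|\le r\max(1,|\tau|).
\]
This contradiction proves the claim.

Thus $H'$ is diagonal modulo $A/p^3$, and $\tau\equiv\pm1\pmod p$. To find the sign, take $Y=[H,\xi]$. We have
\[
\langle[Y,\xi],H\rangle=4\xi_+\xi_-,\qquad \langle[Y,\xi],H'\rangle=4(\tau\xi_+\xi_--\ell u),
\]
and $\|Y\|=\|Y\|'=N$. Since $|\ell u|<N$, \eqref{e:stat} forces $\tau\equiv1\pmod p$.

The matrix $g_0=\frac12(1+HH')$ now lies in $K(p)$ and is diagonal modulo $A/p^3$. It satisfies $g_0H'=Hg_0$, so $\gamma g_0^{-1}$ is diagonal. Conjugating $\xi$ by $g_0$ or by $\gamma$ does not change $N_1\xi_-$ modulo $p$. Hence $\gamma g_0^{-1}\in ZK(p)$. This proves (2) and admissibility.

\emph{Step 3: the Fourier transform.} The bound in (3) follows from (2). By \eqref{e:law}, $\Psi_\sigma$ is right invariant under $K(A)$ and under the diagonal matrices in $K(p)$. With (2), this makes it invariant under addition of $AM_2(\Z_p)+\diag(p^3\Z_p,p^3\Z_p)$. So if $\hat\Psi_\sigma(\gamma/A)\ne0$, then $\gamma$ is integral and antidiagonal modulo $A/p^3$.

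The two vanishing averages of Step 1 now say that $\Psi_\sigma$ has average zero under addition of $\mat0b00$ with $|b|\le r/N_1$, and also of $\mat00c0$ with $|c|\le r/N_0$. Hence the product of the off-diagonal entries of $\gamma$ has valuation at most $1$. The product of its diagonal entries is divisible by $p^2$, so $\gamma$ is nonsingular.
\end{proof}

\subsection{The second test function}\label{s:second}
Suppose now that $\chi$ is trivial. Write $N_0=L^2\Delta$ with $p\mid L$ and $p\mid\Delta$. Apply Lemma \ref{l:arcs} with $U=L$, and put $u_\theta=v_\theta/\|v_\theta\|$.

Let $J=\mat0\kappa10$, so that $J^2=\kappa$ and $JH=-HJ$. Define the orders
\[
\OO_A=\left\{\mat a{\kappa b}cd:\ a,d\in\Z_p,\ b,c\in A\Z_p\right\},\qquad
\OO'=\Z_p+\Delta\Z_pJ,\qquad \OO=\OO'+L\OO_\Delta .
\]
Then $\OO_\Delta=\OO'\oplus H\OO'$ and $\OO=\OO'\oplus LH\OO'$. The dual of $L\OO_\Delta$ for the trace form is $N_1^{-1}JL\OO_\Delta$. For $\gamma\in\OO_\Delta$, let $D(\gamma)$ be the largest $D\mid L$ such that $\gamma\in\OO_{\Delta D}$.

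\begin{proposition}\label{p:second}
Let $(\epsilon_\theta)_{\theta\in(\Z/L\Z)^\times}$ be complex numbers of modulus at most $1$, supported on one class modulo $p$. There is an admissible $\Phi$ such that $\one_{L\Z_p}\otimes\Phi$ is supported on $K$ and
\[
\pi(\one_{L\Z_p}\otimes\Phi)v=\sum_\theta\epsilon_\theta\langle v,u_\theta\rangle u_{-\theta}.
\]
We have $\Psi_\Phi=c\,\Psi$ with $c\asymp L^3\Delta^2$, where $\Psi$ has the following properties.
\begin{enumerate}
\item $\Psi$ is supported on $\OO_\Delta^\times$, and $|\Psi(\gamma)|\le2D(\gamma)$.
\item $\hat\Psi$ is supported on $N_1^{-1}J\OO_\Delta^\times$, and $\hat\Psi(J\gamma/N_1)\ll N_1^{-2}D(\gamma)$. The Fourier transform of $\Psi\one_{\OO_{L\Delta}}$ is supported on $N_1^{-1}J\OO_{L\Delta}^\times$ and is $O(N_1^{-2}L)$.
\item Let $x\in V\cap\OO_\Delta$ with $D=D(x)<L$, and let $t$ run over representatives of $\Z_p/L\Z_p$. Each function $j\mapsto\Psi(t+Lj+x)$ on $\Z_p$ is a sum of characters $\psi(j\nu)$ with coefficients of modulus at most $1$. Every $\nu$ is a nonzero element of $(D/L)\Z_p/\Z_p$, and it occurs $O(D^2)$ times in total.
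\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the construction.} By Lemma \ref{l:arcs}, $u_1$ transforms under $1+L\OO_\Delta$ by the character $\rho(1+Y)=\psi(\tr(JY)/N_1)$. The actions of $n((N_1/L)\Z_p)$ and $a(1+L\Z_p)$ show that this eigenspace is a line. The group $\OO'^\times$ normalizes $1+L\OO_\Delta$ and fixes $\rho$. So $u_1$ is an eigenvector for all of $\OO^\times$, and we keep the name $\rho$ for its character.

This character is trivial on scalars and on $1+LH\OO'$. Hence $\rho(e+LHe')=\rho(e)$ for $e\in\OO'^\times$ and $e'\in\OO'$. Since $eHeH$ is scalar, it follows that $\rho(H\gamma H)=\bar\rho(\gamma)$.

Let $\G=\OO\cap(1+p\OO_1)$. It has volume $\asymp(L\Delta)^{-2}$. By the previous paragraph,
\[
\vol(\G)^{-1}(\bar\rho\one_\G)(H\gamma)=(\one_{L\Z_p}\otimes\Phi_0)(\gamma),
\]
where $\Phi_0$ is the restriction of the left side to $V$. This function acts on $\pi$ by $v\mapsto\langle v,u_1\rangle\pi(H)u_1=\langle v,u_1\rangle u_{-1}$, and $\|\Phi_0\|^2\asymp L^3\Delta^2$. Put $t_\theta=a(1/\theta)$, so that $u_\theta=\pi(t_\theta)u_1$. We take
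\[
\Phi(x)=\sum_\theta\epsilon_\theta\Phi_0(t_\theta^{-1}xt_\theta).
\]

\emph{Step 2: the function $\Psi_{\Phi_0}$.} For $\gamma\in\OO^\times$ we have $\Phi_0(\gamma x\gamma^{-1})=\rho^2(\gamma)\Phi_0(x)$. We claim that $\Psi_{\Phi_0}$ vanishes outside $Z\OO^\times$.

The support of $\Phi_0$ lies in $(1+p\Z_p)H+\Delta\OO_1$. For $x$ in the support and $h\in V\cap L\OO_\Delta$, we have $\Phi_0(x+h)=\psi(-\tr(Jx^{-1}h)/N_1)\Phi_0(x)$. So the support of $\hat\Phi_0$ lies in $N_1^{-1}(JH+p\OO_1)$.

Suppose that $\Psi_{\Phi_0}(\gamma)\ne0$. Then each of these two supports meets its conjugate by $\gamma$. Any two elements congruent to $H$ and $JH$ modulo $p\OO_1$ generate $\OO_1$. So $\gamma$ normalizes $\OO_1$ and acts trivially on $\OO_1/p\OO_1$. The order $\OO_1$ is maximal or of Iwahori type, so after scaling we have $\gamma\in\OO_1^\times$.

We also have $\gamma x=x'\gamma$ for some $x,x'$ in the support of $\Phi_0$. The off-diagonal entries of this equation give $\gamma\in\OO_\Delta^\times$. Hence $\gamma$ normalizes $1+L\OO_\Delta$, and by orthogonality it must fix the character $\rho^2$ of this group. This means that $J\gamma-\gamma J\in JL\OO_\Delta$. Writing $\gamma=e+He'$ with $e,e'\in\OO'$, we have $J\gamma-\gamma J=2JHe'$. So $e'\in L\OO'$, which proves the claim.

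Consequently $\Psi_\Phi=\|\Phi_0\|^2\Psi$, where
\begin{equation}\label{e:Psi}
\Psi(\gamma)=\sum_{\theta,\theta'}\epsilon_\theta\bar\epsilon_{\theta'}(\rho^2\one_{\OO^\times})(t_\theta^{-1}\gamma t_{\theta'}).
\end{equation}
Since $\theta\equiv\theta'\pmod p$, the support lies in $ZK(p)$. The average of $\Phi$ under $n((N_1/L)\Z_p)$ is zero. So $\Phi$ is admissible.

\emph{Step 3: the three properties.} For $\gamma=\mat a{\kappa b}cd\in\OO_\Delta^\times$, a pair contributes to \eqref{e:Psi} only if
\begin{equation}\label{e:pairs}
a\theta\equiv d\theta'\pmod L,\qquad b\theta\theta'\equiv c\pmod{L\Delta}.
\end{equation}
These conditions determine $\theta^2$ modulo $L/D(\gamma)$, and $\theta'$ in terms of $\theta$. This proves (1).

Let $\G'$ be one of the groups $\OO^\times$ and $\OO^\times\cap\OO_{L\Delta}$. For $\gamma\in\G'$ and $h\in L\OO_\Delta$,
\[
\rho^2(\gamma+h)=\rho^2(\gamma)\psi\big(2\tr(J\gamma^{-1}h)/N_1\big).
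\]
So the Fourier transform of $\rho^2\one_{\G'}$ is supported on $N_1^{-1}J\G'$. It has constant modulus there because $\rho^2$ is a character. By Plancherel this modulus is $\asymp N_1^{-2}$. As $J$ normalizes the diagonal torus, counting pairs as in (1) gives (2).

For (3), let $\gamma=t+x$. We may assume that $t$ is a unit and $p\mid x_0$, since otherwise there are no terms. Write $(b,c)=\Delta D(b_0,c_0)$. If \eqref{e:pairs} has a solution, then $b_0$ and $c_0$ are units. We have $\gamma+Lj=\gamma(1+Lj\gamma^{-1})$. So replacing $\gamma$ by $\gamma+Lj$ multiplies the $(\theta,\theta')$ term of \eqref{e:Psi} by $\psi(j\nu)$, where
\[
\nu=-\frac{2\kappa L(b\theta'+c/\theta')}{N_1\det\gamma}\equiv\frac DL\,\nu_0\pmod{\Z_p},\qquad \nu_0=\frac{\omega b_0(\theta+\theta')}{\det\gamma}.
\]
Here $\omega=-2\kappa N_0/N_1$ is a unit, and hence so is $\nu_0$. By \eqref{e:pairs},
\[
\nu_0^2\equiv\frac{\omega^2b_0c_0(a+d)^2}{ad(\det\gamma)^2}=\frac{4\omega^2b_0c_0\,t^2}{(t^2-x_0^2)(t^2+\det x)^2}\pmod{L/D}.
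\]
The logarithmic derivative in $t$ of the right side is congruent to $-4/t$ modulo $p$, which is a unit. By Hensel's lemma, a given $\nu$ arises from $O(1)$ classes $t$ modulo $L/D$, and so from $O(D)$ classes modulo $L$. Each of these admits at most $2D$ pairs $(\theta,\theta')$.
\end{proof}

\section{Sup-norms of global newforms}\label{s:global}

\subsection{Statement of result}
Let $\pi$ now be the cuspidal representation of $\GL_2(\A)$ attached to $f\otimes\eta$. For $v\in\pi_p$, let $\phi_v\in\pi$ be the form that has component $v$ at $p$ and is spherical at all other places. We normalize the map $v\mapsto\phi_v$ to be an isometry for the probability measure. Put $\phi=\phi_{v_0}$, so that $\|f\|_\infty=\|\phi\|_\infty$.

\begin{theorem}\label{t:main}
We have $\|\phi\|_\infty\ll N^{1/6+\eps}+N^{1/8+\eps}C^{1/12}$. If $\chi$ is trivial, then $\|\phi\|_\infty\ll N^{9/44+\eps}$.
\end{theorem}

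By strong approximation it suffices to bound $\phi(g)$ for $g=kg_\infty$, where $k\in K=\GL_2(\Z_p)$ and $g_\infty\in n(\mathbb R)a(y)$ with $y\ge\sqrt3/2$. We fix such a $g$. For a smooth finite rank operator $T$ on $\pi_p$, put
\[
\KK(T)=\sum_v\phi_{Tv}(g)\overline{\phi_v(g)},
\]
where $v$ runs over an orthonormal basis.

\subsection{The bound via the Whittaker expansion}
For $m\in\Z[1/p]\setminus\{0\}$, let $m'$ be the positive prime-to-$p$ part of $m$. The Whittaker expansion reads
\begin{equation}\label{e:whit}
\phi_v(k\,n(x)a(y))=c_\pi\sum_m\frac{\lambda_\pi(m')}{\sqrt{m'}}\,(\pi_p(k)v)(m)\,W_\infty(my)\,e^{2\pi imx},
\end{equation}
where $W_\infty$ is bounded and decays exponentially. We use the standard estimates
\begin{equation}\label{e:RS}
c_\pi\ll N^\eps,\qquad \sum_{l\le Y}|\lambda_\pi(l)|^2\ll Y(NY)^\eps .
\end{equation}
The first is due to Hoffstein and Lockhart \cite{HL}. Both are recorded in \cite[\S3.4]{Sa}.

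\begin{lemma}\label{l:fourier}
If $P$ is the orthogonal projection onto a space of $K(N_1)$-fixed vectors, then $\KK(P)\ll N_1^{1+\eps}$. Moreover $|\phi(g)|^2\ll N^\eps(N_1/y+N_1^{1/2})$.
\end{lemma}

\begin{proof}
Let $v$ be fixed by $K(N_1)$. Suppose that $|\pi_p(k)v|\le w$, where $w$ is invariant under $1+R\Z_p$ and $R\mid N_1$. In \eqref{e:whit} we have $m\in N_1^{-1}\Z$, and the terms with $|m|>N^\eps/y$ are negligible. Each coset of $1+R\Z_p$ contains $O(1+N^\eps N_1/(Ry))$ of the remaining $m$. By Cauchy--Schwarz and \eqref{e:RS},
\[
|\phi_v(g)|^2\ll N^\eps(R+N_1/y)\|w\|^2 .
\]
Now $\KK(P)$ is the maximum of $|\phi_v(g)|^2$ over unit vectors in the image of $P$. So the choice $R=N_1$, $w=|\pi_p(k)v|$ gives the first claim. For the second, use Lemma \ref{l:majorant} with $R\asymp N_1^{1/2}$.
\end{proof}

\subsection{The theta inequality}
Given a Schwartz function $F_p$ on $M_2(\Q_p)$, let $F$ be its product with $\one_{M_2(\Z_\ell)}$ at the primes $\ell\ne p$ and with $e^{-\pi\|\gamma\|^2}$ at infinity. Here $\|\cdot\|$ is the Frobenius norm. Let $\omega$ be the Weil representation of $\SL_2(\A)$ attached to $(M_2,\det)$. Thus $n(u)$ multiplies $F$ by $\psi(u\det)$, and $\bar n(u)$ multiplies $\hat F$ by $\psi(-u\det)$. For $W\in\pi_p$, put
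\[
I(F_p,W)=\int_{[\SL_2]}\ \sum_{\gamma\in M_2(\Q)}(\omega(s)F)(g^{-1}\gamma g)\ \overline{\phi_W(s)}\,ds,
\]
where $[\SL_2]=\SL_2(\Q)\backslash\SL_2(\A)$.

\begin{lemma}\label{l:lift}
Suppose that $F_p$ is supported on $K$ and that $W(\det\gamma)=1$ on its support. Then $I(F_p,W)=\beta\,\KK(\pi_p(F_p))$, where $\beta$ depends only on $\pi$ and $|\beta|\gg N^{-\eps}$.
\end{lemma}

\begin{proof}
Extend $\omega$ to triples $(s,g_1,g_2)\in\GL_2(\A)^3$ with $\det s=\det(g_1^{-1}g_2)$, by letting $(a(\nu),g_1,g_2)$ send $F$ to $|\nu|F(g_1^{-1}\cdot g_2)$. We use Shimizu's theorem on the resulting theta kernel (\cite{Sh}; see also \cite[\S II.1]{Wa} and \cite[\S5]{HK}). It says that integrating the kernel in $s$ against $\overline{\phi_W}$ gives an element $\mathcal I(g_1,g_2)$ of $\pi\otimes\bar\pi$. It also says that integrating the kernel in $(g_1,g_2)$ against $\overline{\phi_{v_1}(g_1)}\phi_{v_2}(g_2)$ gives an element $\varphi$ of $\pi$. Both are spherical outside $p$.

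The Whittaker coefficient of $\varphi$ selects the terms with $\gamma\in\SL_2(\Q)$. After unfolding, its value at $a(\nu)$ is a fixed constant times
\[
|\nu|\int_{\gamma\in a(\nu)\SL_2(\A)}F(\gamma)\langle\pi(\gamma)\phi_{v_2},\phi_{v_1}\rangle\,d\gamma .
\]
This is a product of local integrals. At $\ell\ne p$ the factor is the spherical Whittaker function with value $1$ at the identity. At infinity it is a multiple of $W_\infty$, and the multiple depends continuously on $\pi_\infty$. It is nonzero, because the Mellin transform of this factor is the Godement--Jacquet integral of the Gaussian.

Let $W'$ be the factor at $p$. Comparing with \eqref{e:whit} gives $\varphi=\beta'\phi_{W'}$ with $|\beta'|\asymp|c_\pi|^{-1}$. By our hypothesis, $\langle W',W\rangle$ is a fixed multiple of $\langle\pi_p(F_p)v_2,v_1\rangle$. By Fubini, $\langle\varphi,\phi_W\rangle$ is a fixed multiple of the integral of $\mathcal I(g_1,g_2)\overline{\phi_{v_1}(g_1)}\phi_{v_2}(g_2)$. These pairings determine $\mathcal I$, and we get
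\[
\mathcal I(g_1,g_2)=\beta\sum_v\phi_{\pi_p(F_p)v}(g_1)\overline{\phi_v(g_2)}
\]
with $|\beta|\asymp|c_\pi|^{-1}$. Now take $g_1=g_2=g$ and use \eqref{e:RS}.
\end{proof}

Write $\|\gamma\|_g=\|g_\infty^{-1}\gamma g_\infty\|$. For a locally constant function $\Psi$ supported on $K$ and for $B>0$, put
\begin{equation}\label{e:S}
\begin{split}
S(\Psi,B)&=B^{-2}\sum_{\gamma\in M_2(\Z)}\Psi(k^{-1}\gamma k)\,e^{-\pi\|\gamma\|_g^2/B^2}\\
&=B^2\sum_{\gamma\in M_2(\Z[1/p])}\hat\Psi(k^{-1}\gamma k)\,e^{-\pi B^2\|\gamma\|_g^2}.
\end{split}
\end{equation}
The second equality is Poisson summation. Let $E(\Psi)=\int_0^\infty|S(\Psi,B)|\,dB/B$.

\begin{proposition}\label{p:theta}
Let $\Phi_1$ be a multiple of the indicator function of a coset of $R\Z_p$, where $R\mid N$. Let $\Phi$ be admissible, and let $W$ be fixed by $K(N^2)$. Then
\[
|I(\Phi_1\otimes\Phi,W)|^2\ll N^\eps\|W\|^2\|\Phi_1\|^2\big(\|\Phi\|^2+E(\Psi_\Phi)\big).
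\]
\end{proposition}

Splitting $M_2(\Z_2)$ by the parity of the trace writes the theta kernel as $\vartheta_0\Theta_0+\vartheta_1\Theta_1$. Here $\vartheta_i$ is a unary theta series with component $\Phi_1$ at $p$, and $\Theta_i$ is a theta series for $V$ with component $\Phi$ at $p$. Their absolute values are functions on $[\SL_2]$. By Cauchy--Schwarz, the proposition follows from the next two lemmas.

\begin{lemma}
We have $\int_{[\SL_2]}|\phi_W\vartheta_i|^2\ll N^\eps\|W\|^2\|\Phi_1\|^2$.
\end{lemma}

\begin{proof}
Translate by $\diag(R,R^{-1})\in\SL_2(\Q_p)$ and rescale. We may then assume that $\Phi_1$ is the indicator function of a coset of $\Z_p$, and that $W$ is fixed by $K(N^4)$.

The group $\SL_2(\Z_p)$ fixes $\one_{\Z_p}$ and normalizes the action of the Heisenberg group. So for $k'\in\SL_2(\Z_p)$, the function $|\omega(k')\Phi_1|$ is again the indicator function of a coset of $\Z_p$. Hence $|\vartheta_i|^2\ll h^{1/2}$ at height $h\ge1/2$ in the standard Siegel set.

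The average over $k'$ of $|(\pi_p(k')W)(m)|^2$ is unchanged when $m$ is multiplied by the square of a unit. It is therefore at most $2\|W\|^2$. It vanishes unless $m\in N^{-4}\Z_p$. By Parseval, \eqref{e:whit} and \eqref{e:RS}, the mean of $|\phi_W|^2$ at height $h$ is $O(N^\eps\|W\|^2)$. It remains to integrate against $h^{1/2}\,dh/h^2$.
\end{proof}

\begin{lemma}
We have $\int_{[\SL_2]}(|\Theta_0|^2+|\Theta_1|^2)\ll\|\Phi\|^2+E(\Psi_\Phi)$.
\end{lemma}

\begin{proof}
Let $\Phi^{(i)}$ be the function on $V(\A)$ that defines $\Theta_i$. We leave the conjugation by $g$ out of the notation, as it commutes with every step. Put
\[
\WW(x,\xi)=\sum_i\int_{V(\A)}\Phi^{(i)}(x+h/2)\overline{\Phi^{(i)}(x-h/2)}\,\psi(\tr h\xi)\,dh .
\]
This is a product of local functions $\WW_v$. The Weil representation acts on $\WW$ through the linear action of $\SL_2$ on pairs $(x,\xi)$; write $\WW^s$ for the translate by $s$. By Poisson summation,
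\[
|\Theta_0(s)|^2+|\Theta_1(s)|^2=\sum_{x,\xi\in V(\Q)}\WW^s(x,\xi).
\]
We sort the pairs $(x,\xi)$ by rank. The zero pair contributes $\WW(0,0)\ll\|\Phi\|^2$.

\emph{Rank two.} The group $\SL_2(\Q)$ acts freely on these pairs, and the orbits are indexed by $\zeta=[x,\xi]\in V(\Q)\setminus\{0\}$. Unfolding gives $\sum_\zeta\prod_vO_v(\zeta)$, where $O_v$ is the density of the pushforward of $\WW_v$ under the bracket.

For $u\in V$, put $Y=\frac12\operatorname{ad}u$. Then $(1+Y)(1-Y)^{-1}$ is conjugation by $1+u$, and $\det(1-Y)=\det(1+u)$. Fourier inversion in $\xi$ therefore gives
\begin{align*}
\int O_v(\zeta)\psi(-\tr u\zeta)\,d\zeta&=\int\Phi_v(x+Yx)\overline{\Phi_v(x-Yx)}\,dx=G_v(1+u),\\
G_v(\gamma)&:=|\det\gamma|_v^{-1}\int\Phi_v(\gamma x\gamma^{-1})\overline{\Phi_v(x)}\,dx,
\end{align*}
with a sum over $i$ understood when $v=2$.

For $v\ne p$, the function $G_v$ is bi-invariant under the maximal compact subgroup. At $\diag(a,d)$ it is a constant times $\max(|a|_v,|d|_v)^{-2}$ for finite $v$, and a constant times $(a^2+d^2)^{-1}$ for $v=\infty$. So at every place
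\[
G_v(\gamma)=c_v\int\Psi_v(t\gamma)|t|^2\,d^\times t,
\]
where $\Psi_p=\Psi_\Phi$, $\Psi_\ell=\one_{M_2(\Z_\ell)}$ and $\Psi_\infty=e^{-\pi\|\cdot\|^2}$. We have $c_\ell=1-\ell^{-2}$ for $\ell\nmid2p$.

Let $\tilde\Psi_v(t,\cdot)$ be the Fourier transform of $x\mapsto\Psi_v(t+x)$. Then $O_v(\zeta)=c_v\int\tilde\Psi_v(t,\zeta/t)|t|^{-1}d^\times t$ for $\zeta\ne0$. The rank two contribution is thus a constant times
\[
\int_{\Q^\times\backslash\A^\times}\sum_{d\in\Q^\times}\sum_{\zeta\ne0}\tilde\Psi(td,\zeta/t)\,|t|^{-1}d^\times t .
\]
By admissibility, $\Psi_p$ vanishes on $V$ and has integral zero. It is also invariant under $\Z_p^\times$, so $\tilde\Psi_p(t,0)=0$ for all $t$. We may therefore include the terms with $d=0$ or $\zeta=0$. Poisson summation in $\zeta$ then gives $\int\sum_{\gamma\in M_2(\Q)}\Psi(t\gamma)|t|^2d^\times t$. This is a constant times $\int_0^\infty S(\Psi_\Phi,B)\,dB/B$.

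\emph{Rank one.} These terms form the Poincar\'e series, with respect to the upper triangular subgroup, of the function $s\mapsto\sum_{\xi\ne0}\WW^s(0,\xi)$. In Iwasawa coordinates $s=n(b)\diag(t^{-1},t)k'$, this function is $\sum_{\xi\ne0}\WW^{k'}(0,t\xi)$, and the measure is $|t|^2d^\times t\,dk'$. We have
\[
\int\WW^{k'}(0,\xi)\,d\xi=\sum_i|(\omega(k')\Phi^{(i)})(0)|^2=0,
\]
because every conjugation invariant functional vanishes on $\Phi$. By Poisson summation the sum over $\xi$ stays bounded as $|t|\to0$, so we may unfold. We obtain a multiple of $\mathcal Z(Q,2)$, where
\[
\mathcal Z(Q,w)=\int_{\Q^\times\backslash\A^\times}\sum_{\xi\ne0}Q(t\xi)|t|^w\,d^\times t,\qquad Q(\xi)=\int\WW^{k'}(0,\xi)\,dk' .
\]
For any Schwartz function in place of $Q$, this Tate integral continues meromorphically with poles at most at $w=0$ and $w=3$.

For $\xi\in V(\Q_p)$ with $\det\xi\ne0$, the integral $\int Q_p(t\xi)|t|^2d^\times t$ is a multiple of $\iint\WW_p(e_1\xi,e_2\xi)\,de_1\,de_2$. Integrating in $e_2$ restricts $h$ to $\xi^\perp$, and conjugation by $\xi$ interchanges $e_1\xi\pm h/2$. So we get a multiple of $G_p(\xi)$, which is zero by admissibility. By continuity the integral vanishes for all $\xi\ne0$.

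It follows that $Q'_p(\xi)=\sum_{j\ge0}p^{-2j}Q_p(p^j\xi)$ has compact support, and hence is a Schwartz function. Let $Q'$ agree with $Q$ at the other places. Since $Q_p(\xi)=Q_p'(\xi)-p^{-2}Q_p'(p\xi)$, we have $\mathcal Z(Q,w)=(1-p^{w-2})\mathcal Z(Q',w)$. This vanishes at $w=2$.
\end{proof}

\subsection{Counting matrices}
Let $\Lambda_A^+$ be the lattice of $\gamma\in M_2(\Z)$ for which $k^{-1}\gamma k$ is diagonal modulo $A$. Define $\Lambda_A^-$ in the same way with ``antidiagonal''. Put
\[
\NN^\pm(A,B)=B^{-2}\sum_{\gamma\in\Lambda_A^\pm,\ \det\gamma\ne0}e^{-\pi\|\gamma\|_g^2/B^2}.
\]

\begin{lemma}\label{l:count}
For $B>0$ we have
\begin{align*}
\NN^+(A,B)&\ll\min(1,B)\big(1+(1+B)y/A+B^2/A^2\big),\\
\NN^-(A,B)&\ll\min(1,B)(1+y/A)(1+B^2/A^2).
\end{align*}
For $B\ge1$, if $x$ runs over the trace zero parts of the classes in $\Lambda_A^+/\Z$, then
\[
\sum_xe^{-\pi\|x\|_g^2/B^2}\ll B\,(1+By/A+B^2/A^2).
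\]
\end{lemma}

\begin{proof}
Let $d_j^\pm$ be the least covolume, for $\|\cdot\|_g$, of a rank $j$ sublattice of $\Lambda_A^\pm$. If the lattice vectors of norm at most $B$ span a space of dimension $j$, then there are $O(B^j/d_j^\pm)$ of them.

The matrix $e=\mat0100$ has norm $1/y$, and every integer matrix outside $\Z e$ has norm $\gg1$. One of the off-diagonal entries of $k^{-1}ek$ is a unit, so $\Lambda_A^+\cap\Z e=A\Z e$. Hence
\[
d_1^+,\ d_2^+\gg\min(1,A/y),\qquad d_1^-\gg1/y .
\]
We have $d_4^\pm=A^2$, and the dual of $\Lambda_A^\pm$ for the trace form is $A^{-1}\Lambda_A^\mp$. Therefore $d_2^-=d_2^+$ and $d_3^\pm=Ad_1^\mp$.

For $B\ge1$, the ball of radius $B$ thus contains $O(B^2(1+By/A+B^2/A^2))$ vectors of $\Lambda_A^+$. A nonsingular integer matrix has norm at least $1$, which takes care of the case $j=1$ for $\Lambda_A^-$. So the ball contains $O(B^2(1+y/A)(1+B^2/A^2))$ nonsingular vectors of $\Lambda_A^-$. Dyadic summation gives the first two bounds. For the third, note that each class with $\|x\|_g\le B$ contains $\gg B$ matrices of norm at most $2B$.
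\end{proof}

\subsection{Conclusion: the general case}
Let $U$ be as in Section \ref{s:first}, so that $U^3\asymp\max(N_1,C)$. It suffices to prove that
\begin{equation}\label{e:goal}
|\phi(g)|^2\ll N^\eps(N_1U)^{1/2}.
\end{equation}
Note that $N_1/U\ll(N_1U)^{1/2}$. By Lemma \ref{l:fourier} we may therefore assume that $y\le U$.

By Lemma \ref{l:proj},
\begin{equation}\label{e:tele}
|\phi(g)|^2\le\KK(P_U)=\frac{p^3}U\KK(P_{p^3})+\sum_{p^4\mid A\mid U}\frac AU\,\KK(P_A-p^{-1}P_{A/p}).
\end{equation}
The first term is $O(N_1^{1+\eps}/U)$ by Lemma \ref{l:fourier}.

For the other terms, let $\Phi_1=U\one_{1+U\Z_p}$ and $W=\one_{1+U\Z_p}$. Then $\|\Phi_1\|\|W\|\ll1$, and $W$ is fixed by $K(N^2)$. Regard $I(\Phi_1\otimes\Phi,W)$ as a linear functional $I(\sigma)$ of $\sigma=\hat\Phi$. By Lemmas \ref{l:proj} and \ref{l:lift}, we have $I(\sigma_A)=\beta\KK(P_A)$.

Let $u\in X\Z_p$. Since $U^2\mid X$, the element $\bar n(u)$ fixes $\Phi_1$, and it multiplies $\sigma(\xi)$ by $\psi(-u\det\xi)$. By Lemma \ref{l:eigen} it acts on $W$ by a character of $u$. A change of variables in $s$ therefore gives a $d\in\Q_p$ with
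\[
I\big(\psi(-u\det)\,\sigma\big)=\psi(-ud)\,I(\sigma)
\]
for all such $u$ and all $\sigma$. Averaging over $u$, we find that $I(\sigma)=I(\sigma\cdot\one_{\mathcal D}\circ\det)$, where $\mathcal D=d+X^{-1}\Z_p$.

It thus remains to bound $I(\hat\Phi)$ for the functions $\Phi$ of Proposition \ref{p:first}. Use the first expression in \eqref{e:S} for $B\le1$ and the second for $B\ge1$. With Lemma \ref{l:count} this gives
\[
\frac{E(\Psi_\Phi)}{\|\Phi\|^2}\ll\int_0^1\NN^+(A/p^3,B)\frac{dB}B+\int_1^\infty\NN^-(A/p^3,A/B)\frac{dB}B\ll\Big(1+\frac yA\Big)\log N .
\]
By Proposition \ref{p:theta} and $X\asymp U^2$, the square of the term indexed by $A$ in \eqref{e:tele} is
\[
\ll N^\eps\,\frac{A^2}{U^2}\cdot\frac{N_1X}A\Big(1+\frac yA\Big)\ll N^\eps N_1(A+y)\ll N^\eps N_1U .
\]
This proves \eqref{e:goal}, and with it the first assertion of Theorem \ref{t:main}.

\subsection{Conclusion: trivial character}
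In Section \ref{s:second} choose $L\asymp N_1^{4/11}$, so that $\Delta\asymp N_1^{3/11}$. We must show that $|\phi(g)|^2\ll N_1^{9/11+\eps}$. By Lemma \ref{l:fourier} we may assume that $y\le\Delta$.

The vector $v_0$ lies in the span of the orthonormal vectors $u_\theta$. Hence $|\phi(g)|^2\le\sum_\theta|\phi_{u_\theta}(g)|^2$. As $\chi$ is trivial, $\phi$ is a constant multiple of a real valued function. The numbers $\phi_{u_{\pm\theta}}(g)$ are, up to the same factor, opposite Fourier coefficients of $x\mapsto\phi(gn(x))$ on $(N_1/L)\Z_p$. So they have the same modulus.

Restrict $\theta$ to one class modulo $p$. Choose $\epsilon_\theta$ so that $\epsilon_\theta\phi_{u_{-\theta}}(g)\overline{\phi_{u_\theta}(g)}=|\phi_{u_\theta}(g)|^2$. Apply Proposition \ref{p:second}, Lemma \ref{l:lift} and Proposition \ref{p:theta} with $W=\one_{\Z_p^\times}$. Since $\Psi(1)\le2L$, we obtain
\begin{equation}\label{e:fourth}
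\Big(\sum_\theta|\phi_{u_\theta}(g)|^2\Big)^2\ll N^\eps L^2\Delta^2\big(L+E(\Psi)\big).
\end{equation}
We now show that $E(\Psi)\ll N^\eps L$.

\emph{The range $B\le1$.} Proposition \ref{p:second}(1) gives $S(\Psi,B)\ll L\,\NN^+(\Delta,B)\ll LB$.

\emph{The range $B\ge\Delta^2$.} Proposition \ref{p:second}(2) and the second expression in \eqref{e:S} give
\[
S(\Psi,B)\ll\sum_{D\mid L}D\,\NN^-(\Delta D,N_1/B)\ll\min\Big(1,\frac{N_1}B\Big)\Big(L+\frac{N_1^2}{\Delta^6}\Big).
\]
By our choice of $L$, we have $N_1^2/\Delta^6\asymp L$.

\emph{The range $1\le B\le\Delta^2$.} We split $\Psi$ according to the value $D$ of $D(\gamma)$. First let $D=L$. For $B\le L$, this part contributes $O(L\,\NN^+(L\Delta,B))=O(L)$. For $B\ge L$, it contributes $O(L\,\NN^-(L\Delta,N_1/B))=O(L)$, by the last assertion of Proposition \ref{p:second}(2).

Now let $D<L$. Write $\gamma=t+x$, so that $\|\gamma\|_g^2=2t^2+\|x\|_g^2$. For fixed $x$, the variable $t$ runs over a coset of $\Z$, and the sum over $t$ is trivially $O(DB)$. Alternatively, split $t$ into classes modulo $L$ and apply Poisson summation in each class. By Proposition \ref{p:second}(3), the sum over $t$ is then
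\[
\ll D^2\,\frac BL\sum_{l\ne0}\exp\Big(-\frac\pi2\Big(\frac{BDl}{L^2}\Big)^2\Big)\ll DL .
\]
The matrices that occur lie in $\Lambda_{\Delta D}^+$. By Lemma \ref{l:count}, their contribution to $S(\Psi,B)$ is
\[
\ll\frac{D\min(B,L)}B\Big(1+\frac{By}{\Delta D}+\frac{B^2}{\Delta^2D^2}\Big)\ll D+\frac{Ly}\Delta+\frac{LB}{\Delta^2}\ll L .
\]

Summing over $D$ and integrating over $B$ gives $E(\Psi)\ll L(\log N)^2$. We insert this in \eqref{e:fourth} and sum over the classes modulo $p$. The result is
\[
|\phi(g)|^4\ll N^\eps L^3\Delta^2\ll N_1^{18/11+\eps}\ll N^{9/11+\eps}.
\]
This completes the proof of Theorem \ref{t:main}. \qed

\begin{thebibliography}{BKY}

\bibitem[AT]{AT} E. Assing and R. Toma, \emph{The orbit method in number theory through the sup-norm problem for $\GL(2)$}, arXiv:2503.06224.

\bibitem[BKY]{BKY} V. Blomer, R. Khan and M. Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. 162 (2013).

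\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[Co]{Co} F. Comtat, \emph{Optimal sup norm bounds for newforms on $\GL_2$ with maximally ramified central character}, Forum Math. 33 (2021).

\bibitem[HK]{HK} M. Harris and S. Kudla, \emph{The central critical value of a triple product $L$-function}, Ann. of Math. 133 (1991).

\bibitem[HL]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).

\bibitem[HNS]{HNS} Y. Hu, P. Nelson and A. Saha, \emph{Some analytic aspects of automorphic forms on $\GL(2)$ of minimal type}, Comment. Math. Helv. 94 (2019).

\bibitem[HS]{HS} Y. Hu and A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II: newforms and subconvexity}, Compos. Math. 156 (2020).

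\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[KNS]{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.

\bibitem[Ma]{Ma} S. Marshall, \emph{Local bounds for $L^p$ norms of Maass forms in the level aspect}, Algebra Number Theory 10 (2016).

\bibitem[Ne]{Ne} P. Nelson, \emph{Quantum variance on quaternion algebras, I}, arXiv:1601.02526.

\bibitem[Ra]{Ra} S. Rallis, \emph{Injectivity properties of liftings associated to Weil representations}, Compos. Math. 52 (1984).

\bibitem[Sa]{Sa} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory 11 (2017).

\bibitem[Sh]{Sh} H. Shimizu, \emph{Theta series and automorphic forms on $\GL_2$}, J. Math. Soc. Japan 24 (1972).

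\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. 54 (1985).

\bibitem[Yo]{Yo} M. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016).

\end{thebibliography}

\end{document}
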